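\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{con}[thm]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\upshape(\roman{enumi})}}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\la}{\lambda}
\newcommand{\hh}{\hat h_f}
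\newcommand{\an}{{\rm an}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}

\begin{document}

\title[Small points of almost all endomorphisms]{The dynamical Manin--Mumford and Bogomolov conjectures for almost all endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n,d\geq 2$ and a number field $K$. We prove the dynamical Manin--Mumford and Bogomolov conjectures for $100\%$ of the endomorphisms of $\P^n$ of degree $d$ over $K$, ordered by height. For each of these maps, a proper subvariety of any dimension and degree has only finitely many points of small canonical height. The same is true for an adelic general endomorphism over $\Qb$ in the sense of Xie.

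Both results come from a criterion at a single place, where the reduction of the map has one simple point of indeterminacy. An entropy estimate at this place shows that the iterates of a proper subvariety cannot equidistribute to the equilibrium measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $n\geq 2$ and $d\geq 2$ are fixed. Let $\P^N_{\Z}$ be the space of tuples $F=[F_0:\dots:F_n]$ of forms of degree $d$ in $X_0,\dots,X_n$. The tuples with a common zero form the resultant hypersurface $\sD$, which is defined by a primitive, absolutely irreducible polynomial. Its complement $\End$ parametrizes the endomorphisms of $\P^n$ of degree $d$.

The canonical height of $f\in\End(\Qb)$ is $\hh=\lim_t d^{-t}h\circ f^t$, where $h$ is the Weil height \cite{CS}. It vanishes exactly at the preperiodic points. An irreducible subvariety $V$ of $\P^n_{\Qb}$ is called \emph{small} if $\{x\in V(\Qb)\mid \hh(x)<\epsilon\}$ is Zariski dense in $V$ for all $\epsilon>0$.

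\subsection{Dynamical Manin--Mumford and Bogomolov conjectures}
Zhang \cite{Zh95,Zh06} formulated two conjectures on polarized endomorphisms. For projective spaces they read as follows.

\begin{con}\label{conzhang}
Let $f\in\End(\Qb)$ and let $V\subseteq \P^n_{\Qb}$ be an irreducible subvariety.
\begin{enumerate}
\item (\emph{Manin--Mumford}) If the preperiodic points in $V$ are Zariski dense in $V$, then $V$ is preperiodic.
\item (\emph{Bogomolov}) If $V$ is small, then $V$ is preperiodic.
\end{enumerate}
\end{con}

Part (ii) implies part (i). Some maps coming from abelian varieties with complex multiplication are counterexamples, and the conjectures have been amended to allow for them \cite{GTZ,GT}. We study a property which implies both the original and the amended statements.

\begin{defi}
A map $f\in\End(\Qb)$ has the \emph{finiteness property} if for every closed subvariety $V\subsetneq\P^n_{\Qb}$ there is $\epsilon>0$ such that $\{x\in V(\Qb)\mid\hh(x)<\epsilon\}$ is finite.
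\end{defi}

Our main result is that almost every map has this property.

\begin{thm}\label{thmdensity}
Let $K$ be a number field. Among the $f\in\End(K)\subseteq\P^N(K)$ of height at most $B$, the proportion having the finiteness property tends to $1$ as $B\to\infty$. In particular, Conjecture \ref{conzhang} holds for a set of density one in $\End(K)$.
\end{thm}

\begin{cor}\label{corcons}
For $f$ in a set of density one in $\End(K)$, the following hold.
\begin{enumerate}
\item Every infinite set of preperiodic points is Zariski dense in $\P^n$.
\item The Galois orbits of any sequence of distinct points $x_i$ with $\hh(x_i)\to0$ equidistribute to the equilibrium measure, at every place of $K$.
\item For $x\in\P^n(\Qb)$, every infinite subset of $\bigcup_{t\geq0}f^{-t}(x)$ is Zariski dense.
\end{enumerate}
\end{cor}

\subsubsection{Historical note}
For multiplication maps on abelian varieties, the two conjectures are the theorems of Raynaud \cite{Ray} and of Ullmo and Zhang \cite{Ull,Zh98}. Split endomorphisms of $(\P^1)^n$ were treated by Ghioca, Nguyen and Ye \cite{GNY}; see also \cite{MSW}. Ji and Yap \cite{JY} made this uniform by means of a non-archimedean rigidity theorem.

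Less is known on $\P^n$. Xie \cite{XieF} treated the periodic points of lifts of Frobenius. Dujardin, Favre and Ruggiero \cite{DFR} proved (i) for regular polynomial endomorphisms of $\A^2$ and curves avoiding superattracting orbits at infinity. Gauthier and Taflin \cite{GaT} studied subvarieties of bounded degree. They bounded the number of preperiodic points on such subvarieties, outside an exceptional hypersurface, for general regular polynomial endomorphisms. They also excluded special curves of bounded degree for general endomorphisms of $\P^2$.

The closest result is due to Fakhruddin \cite{Fak}. He proved statement (i) of Corollary \ref{corcons} for \emph{generic} endomorphisms, that is, those lying over the generic point of $\End_{\Q}$. His proof uses monodromy on preperiodic points of all periods, and no map defined over $\Qb$ satisfies its hypothesis.

\subsection{Adelic general endomorphisms}
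Passing from generic points to algebraic points is what Xie \cite{Xie} calls a realization problem. In his work on Zariski dense orbits, he solves such a problem by finding a $p$-adic open set on which local dynamics forces the desired property. As the property is algebraic, it then holds at every algebraic point having \emph{one} Galois conjugate in that set.

This leads to his adelic topology. For a variety $X$ over $\Q$ and an open set $W\subseteq X(\C_p)$, the points of $X(\Qb)$ sent into $W$ by some embedding $\Qb\hookrightarrow\C_p$ form an adelic open set. A property holds for an \emph{adelic general} point if it holds on a nonempty adelic open set. We apply this idea to the parameter space $\End$.

\begin{thm}\label{thmadelic}
An adelic general $f\in\End(\Qb)$ has the finiteness property.
\end{thm}

One $p$-adic open set accounts only for a positive proportion of the rational points. To get density one, we need open sets whose measures have a divergent sum over $p$. So we can afford only a condition of codimension one modulo $p$.

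\subsection{A criterion at one place}
In Section \ref{secmild} we define a dense Zariski open subscheme $\sD^\circ$ of $\sD$. A \emph{mild place} of $f\in\End(\Qb)$ is a finite place of a field of definition at which the reduction of $f\in\P^N$ lies in $\sD^\circ$.

\begin{thm}\label{thmlocal}
Suppose that $f\in\End(\Qb)$ has a mild place. Then every small subvariety $V\neq\P^n$ lies in a proper irreducible preperiodic subvariety. In particular, Conjecture \ref{conzhang} holds for $f$ and all hypersurfaces.
\end{thm}

We combine this with the following auxiliary statement, which we derive from Fakhruddin's results on generic maps.

\begin{pro}\label{properiodic}
There is a nonempty Zariski open $U\subseteq\End_{\Q}$ such that no $f\in U(\Qb)$ has an irreducible periodic subvariety of dimension $q$ with $0<q<n$.
\end{pro}

\subsubsection{Strategy}
We sketch the proof of Theorem \ref{thmlocal}. Let $V$ be small, of dimension $q<n$, with Zariski dense orbit. Work on the Berkovich space at a mild place. By Yuan's theorem \cite{Yuan}, the images under $f^t$ of the canonical measure $\mu_V$ of $V$ converge on average to the equilibrium measure $\mu_f$.

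The reduction $\bar f$ has one point of indeterminacy $o$, and $\mu_f$ is concentrated in the residue discs of the backward orbit of $o$. This phenomenon is familiar in dimension one from DeMarco's work \cite{DeM}. So a $\mu_V$-typical orbit returns again and again to the disc of $o$.

At each return, $f$ magnifies a small piece of an iterate of $V$ to a $q$-cycle $Z$ in the special fiber. Let $z$ be a point with $\bar f^{j-1}(z)=o$. The probability that the next excursion begins at $z$ is essentially
$$d^{-qj}\,\frac{\mult_zZ}{\deg Z}.$$
The points where $\mult_zZ$ is close to $\deg Z$ lie in a linear space of dimension $q$. For $\bar f\in\sD^\circ$, such points carry probability at most $3/4$. Hence the itineraries produce more than $q\log d$ of entropy per unit of time. But B\'ezout's theorem allows only $O(d^{qT})$ itineraries of length $T$, a contradiction. Bounding entropy by degree growth goes back to Gromov \cite{Gro}; see \cite{FTX} for non-archimedean fields.

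\subsection{Further problems}
We do not prove the amended conjectures for every map. For instance, Theorem \ref{thmlocal} says nothing about maps with good reduction everywhere, and our method leaves the following question open.

\begin{que}
Does the finiteness property hold on a nonempty Zariski open subset of $\End(\Qb)$?
\end{que}

\subsection{Organization of the paper}
Section \ref{secsmall} treats the equidistribution of iterates of a small subvariety. Section \ref{secmild} constructs $\sD^\circ$. Section \ref{seclocal} contains the entropy estimate. Proposition \ref{properiodic} is proved in Section \ref{secperiodic}, and the main theorems in Section \ref{secproof}.

\subsection{Notation and Terminology}
\begin{itemize}
\item A \emph{$q$-plane} is a linear subspace of dimension $q$ of $\P^n$.
\item $F^{(s)}$ is the $s$-th iterate of the tuple $F$, viewed as a self-map of $\A^{n+1}$.
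\item A sequence in an irreducible variety is \emph{generic} if each proper closed subset contains only finitely many of its terms.
\item For a random variable $W$ taking finitely many values with probabilities $p_i$, its entropy is $\Ent(W)=-\sum p_i\log p_i$.
\item Cycles and intersection multiplicities are as in \cite{Ful}.
\end{itemize}

\section{Small subvarieties}\label{secsmall}
Let $f$ and a geometrically irreducible subvariety $V\subseteq\P^n$ be defined over a number field $K$, and let $v$ be a finite place of $K$. Let $L\subseteq\C_v$ be the completion of the maximal unramified extension of $K_v$. Berkovich spaces are taken over $L$.

Give $\sO(1)$ its standard metric. Let $\mu_{V,s}$ be the Chambert-Loir measure of $(f^s)^*\sO(1)$ on $V^{\an}$, normalized to have mass one. As $s\to\infty$, these measures converge weakly to the measure $\mu_V$ of the canonical metric \cite{CL}. We write $\mu_f$ for $\mu_{\P^n}$.

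For $x\in\P^n(\overline K)$, let $\delta_x$ be the uniform probability measure on the $\Gal(\overline K/K)$-orbit of $x$, viewed on $\P^{n,\an}$. A small subvariety has canonical height zero by Zhang's inequality \cite{Zh95}. So Yuan's theorem takes the following form; it also holds at archimedean places.

\begin{thm}[{\cite[Theorem 3.1]{Yuan}}]\label{thmyuan}
If $(x_i)$ is a generic sequence in $V(\overline K)$ with $\hh(x_i)\to0$, then $\delta_{x_i}\to\mu_V$ weakly.
\end{thm}

Since $\Qb$ is countable, $V$ is small if and only if such a sequence exists.

\begin{pro}\label{proaverage}
Suppose that $V$ is small and lies in no proper irreducible preperiodic subvariety. Then $\frac1T\sum_{t<T}f^t_*\mu_V\to\mu_f$ weakly.
\end{pro}

\begin{proof}[Proof of Proposition \ref{proaverage}]
We need a standard recurrence principle for Noetherian spaces; compare \cite{Gig,BGT}.

\begin{lem}\label{lemrec}
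Let $m$ be a finitely additive probability measure on the constructible subsets of a variety $X$. For $Z$ closed and irreducible, let $a(Z)$ be the infimum of the measures of the nonempty open subsets of $Z$. Call $Z$ an \emph{atom} if $a(Z)>0$.
\begin{enumerate}
\item Every closed set of positive measure contains an atom.
\item Let $g$ be a morphism from an open subset of $X$ to $X$, with $m(g^{-1}(C))=m(C)$ for all constructible $C$. Then every atom is preperiodic under $g$, and its images are atoms.
\end{enumerate}
\end{lem}

Let $Y$ be a hypersurface. We claim that $\{t\mid f^t(V)\subseteq Y\}$ has density zero. For $C$ constructible, consider the proportion of $t<T$ such that the generic point of $f^t(V)$ lies in $C$. Let $m(C)$ be its limit along a nonprincipal ultrafilter. This measure is $f$-invariant. If the claim fails, we can choose the ultrafilter so that $m(Y)>0$. Lemma \ref{lemrec} then gives a periodic atom of dimension less than $n$. It contains some $f^t(V)$, against our hypothesis.

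Let $\varphi$ be a continuous function and let $\epsilon>0$. There are $\delta>0$ and a hypersurface $Y$ such that
$$\Big|\int\varphi\, d\delta_x-\int\varphi\, d\mu_f\Big|\leq\epsilon\quad\text{whenever } x\notin Y \text{ and } \hh(x)<\delta.$$
Otherwise we could build a generic sequence in $\P^n$ violating Theorem \ref{thmyuan}. Take a generic sequence $(x_i)$ in $V$ with $\hh(x_i)\to0$. If $f^t(V)\not\subseteq Y$, the inequality applies to $f^t(x_i)$ for large $i$. Hence
$$\Big|\int\varphi\, d(f^t_*\mu_V)-\int\varphi\, d\mu_f\Big|\leq\epsilon.$$
By the claim, this holds for a set of $t$ of density one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemrec}]
A minimal closed set of positive measure is irreducible, and its proper closed subsets have measure zero. This gives (i).

In (ii), the domain of $g$ has measure one, so it meets every atom $Z$. By invariance, $a(\overline{g(Z)})\geq a(Z)$. Finitely many distinct irreducible closed sets have pairwise disjoint nonempty open subsets, so $\sum_Za(Z)\leq1$. Therefore the orbit of an atom is finite.
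\end{proof}

\section{Mild degenerations}\label{secmild}
Put $\eta:=1/(n+1)$ and $C_0:=n\log d+2$. We fix once and for all an integer $J\geq2$ such that
\begin{equation}\label{eqJ}
(J+1)(1-d^{-n})^J<\frac{\eta}{16\,C_0J^2}.
\end{equation}

Let $\bar F$ be a point of $\sD$ over an algebraically closed field, and let $\bar f$ be the rational map it defines. Suppose that the base scheme of $\bar F$ is one reduced point $o$. Blow up $o$, and call the exceptional divisor $E$. The forms $\bar F_i$ generate the ample line bundle $\sO(d)(-E)$. So $\bar f$ extends to a finite flat morphism
$$\tilde f:{\rm Bl}_o\P^n\to\P^n$$
of degree $d^n-1$. It maps $E$ isomorphically onto a hyperplane $H_o$. Define
$$S_1:=\{o\},\qquad S_{j+1}:=\{z\neq o\mid \bar f(z)\in S_j\},\qquad S:=S_1\cup\dots\cup S_J.$$
The sets $S_j$ are finite and pairwise disjoint, and the base locus of $\bar F^{(s)}$ is $S_1\cup\dots\cup S_s$. For $z\in S_j$ we write $j(z):=j$.

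\begin{defi}
The tuple $\bar F$ is \emph{mild} if it satisfies the following conditions.
\begin{enumerate}
\item[(M1)] Its base scheme is one reduced point $o$.
\item[(M2)] $S\cap H_o=\emptyset$, and $\tilde f$ is \'etale over $S_1\cup\dots\cup S_{J-1}$.
\item[(M3)] For $0<q<n$ and every $q$-plane $\Pi$, we have
$\sum_{z\in S\cap\Pi}d^{-qj(z)}\leq 3/4.$
\end{enumerate}
\end{defi}

\begin{pro}\label{promild}
The mild tuples are the geometric points of a dense open subscheme $\sD^\circ$ of $\sD$.
\end{pro}

\begin{proof}[Proof of Proposition \ref{promild}]
The universal base scheme is proper and surjective over the integral scheme $\sD$. So (M1) is an open condition, and where it holds the base scheme is a section. Blowing up this section gives a family of finite flat maps $\tilde f$. By induction on $j$, (M2) is open, and where it holds the $S_j$ are finite \'etale over the base. Condition (M3) asks that certain subsets of $S$ lie in no $q$-plane, so it is open too. It remains to find one mild tuple.

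Choose general complex forms $g_1,\dots,g_n$ of degree $d$. They meet transversally in a set $P$ of $d^n$ points of $\A^n=\{X_0\neq0\}$. Any $n+1$ points of $P$ span $\P^n$. Indeed, $P$ is a general divisor of $|\sO(d)|$ on the irreducible nondegenerate curve $g_1=\dots=g_{n-1}=0$. So the monodromy on $P$ is the full symmetric group \cite[Chapter III, \S1]{ACGH}. If one set of $n+1$ points were dependent, all would be, and $P$ would lie in a hyperplane. This is impossible because the curve has degree $d^{n-1}$.

Pick $o\in P$ and a linear form $\ell$ vanishing at $o$ and at no other point of $P$. For $A\in\GL_n(\C)$, consider the tuple over $\C((t))$
$$\bar F:=[\,t\ell^d:A(g_1,\dots,g_n)\,].$$
It satisfies (M1), with $H_o=\{X_0=0\}$. In affine coordinates, $\bar f=t^{-1}Ag/\ell^d$.

For $p\in P\setminus\{o\}$, let $\chi_p$ be the local inverse of $Ag/\ell^d$ with $\chi_p(0)=p$. Its derivative at $0$ is $M_p=\ell(p)^d(dg_p)^{-1}A^{-1}$. We take $A$ general, so that
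\begin{equation}\label{eqparallel}
M_p(p_1-p_2)\ \text{ is not parallel to }\ p_3-p_4
\end{equation}
for all $p$ and all $p_1\neq p_2$, $p_3\neq p_4$ in $P$.

For $y\in\C[[t]]^n$, the points $\psi_p(y):=\chi_p(ty)\in\C[[t]]^n$ are $d^n-1$ distinct preimages of $y$. This proves (M2). For a word $u=p_1\cdots p_m$ in $P\setminus\{o\}$, put $\psi_u:=\psi_{p_1}\circ\dots\circ\psi_{p_m}$ and $M_u:=M_{p_1}\cdots M_{p_m}$. Then $S_{m+1}=\{\psi_u(o)\mid |u|=m\}$, and
\begin{equation}\label{eqcluster}
\psi_u(y)-\psi_u(y')\equiv t^mM_u(y-y')\mod t^{m+1}.
\end{equation}

Let $\Pi$ be a $q$-plane. To check (M3), we may assume that it meets $S$ and is defined over $\C((t))$. Put $\sigma(u):=0$ if $|u|=J$, and for $|u|<J$ put
$$\sigma(u):=d^{-q}\Big({\bf 1}_{\Pi}(\psi_u(o))+\sum_{p\neq o}\sigma(up)\Big).$$
The sum in (M3) is $\sigma(\emptyset)$. Let $P(u)\subseteq P$ index the nonzero terms in the parentheses, the first term being indexed by $o$.

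The direction of $\Pi\cap\A^n$ reduces modulo $t$ to a $q$-dimensional subspace of $\C^n$. By \eqref{eqcluster}, this subspace contains $M_u(p-p')$ for all $p,p'\in P(u)$. Hence $|P(u)|\leq q+1$. Since $q+1\leq d^q$, descending induction gives $\sigma\leq1$.

If $q\geq2$, the same induction gives $\sigma\leq1/2$, because $d^{-q}(1+q/2)\leq1/2$. Let $q=1$. If $|P(u)|\leq1$, then $\sigma(u)\leq1/2$. If $|P(u)|=2$, then $|P(up)|\leq1$ for all $p$ by \eqref{eqparallel}, and so $\sigma(u)\leq\frac12(1+\frac12)=\frac34$.
\end{proof}

\section{Local dynamics at a mild place}\label{seclocal}
We keep the notation of Section \ref{secsmall} and assume that $v$ is mild. Let $O$ be the valuation ring of $L$, with uniformizer $\varpi$ and residue field $k$. Represent $f$ by a tuple $F$ over $O$ with reduction $\bar F\in\sD^\circ(k)$. The set
$$\Omega:=\red^{-1}(S)\subseteq\P^{n,\an}$$
is a finite union of residue discs, so it is open. We show that $\mu_f$ gives almost all its mass to $\Omega$, while the iterates of a proper subvariety do not.

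\subsection{Itineraries}\label{subsecitin}
Let $V\subseteq\P^n_L$ be geometrically irreducible of dimension $q\geq1$. Let $\sV_m$ be the Zariski closure in $(\P^n_O)^{m+1}$ of the image of $V$ under $(\mathrm{id},f,\dots,f^m)$. Let $\Gamma_m$ be the $q$-cycle of its special fiber. A point $(u_0,\dots,u_m)$ of the special fiber satisfies
\begin{equation}\label{eqrule}
u_t=o\quad\text{or}\quad u_{t+1}=\bar f(u_t)\qquad(0\leq t<m).
\end{equation}
Hence the last projection $\sV_m\to\P^n_O$ is finite.

Choose a complete discretely valued extension $L'/L$, with uniformizer $\varpi$, whose residue field $k'$ is algebraically closed of large transcendence degree over $k$. Choose linear forms $\ell_1,\dots,\ell_q$ over its valuation ring, such that the residues of their coefficients are algebraically independent over $k$.

For $s\geq0$, let $X_s$ be the set of geometric points of $V$ where all the $\ell_a\circ F^{(s)}$ vanish, counted with intersection multiplicity. It has $d^{qs}\deg V$ elements, and we give it the uniform probability measure. The \emph{itinerary} of $x\in X_s$ is the sequence $x_0,\dots,x_s$, where $x_t\in\P^n(k')$ is the reduction of $f^t(x)$.

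Let $m\leq s$ and put $G_a:=\ell_a\circ F^{(s-m)}$, viewed as forms on the last factor of $\sV_m$. The base locus of $\bar F^{(s-m)}$ is finite. So the reductions $\bar G_a$ have finitely many common zeros on $\Gamma_m$. For $u\in\sV_m(k')$ we get
\begin{equation}\label{eqconserv}
\#\{x\in X_s\mid (x_0,\dots,x_m)=u\}=i(u;\bar G_1\cdots\bar G_q\cdot\Gamma_m).
\end{equation}
This is conservation of number. Both sides equal the Samuel multiplicity of the parameter ideal $(\varpi,G_1,\dots,G_q)$ at $u$, by the associativity formula.

Apply the same formula with $m=s$ to the normalization of $\sV_s$. On a component $C$ of its special fiber, the $\bar\ell_a$ have $\deg_{\sO(1)}C$ common zeros, and these lie over the generic point of $C$. Only one point of $V^{\an}$ reduces to this generic point. So this point receives $\deg_{\sO(1)}C$ elements of $X_s$, times the multiplicity of $C$. These weights define the Chambert-Loir measure. Therefore \emph{the image in $V^{\an}$ of the uniform measure on $X_s$ is $\mu_{V,s}$}.

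\subsection{The equilibrium measure}

\begin{pro}\label{promuf}
We have $\mu_f(\Omega)\geq1-(J+1)(1-d^{-n})^J$.
\end{pro}

\begin{proof}[Proof of Proposition \ref{promuf}]
Take $V=\P^n$ and $s\geq2J$. Then $X_s$ is a fiber of $f^s$. A random element is obtained by choosing preimages one after another, uniformly with multiplicity.

Let $y$ be a point with reduction $\bar y$, and let $z\neq o$ satisfy $\bar f(z)=\bar y$. The number of preimages of $y$ reducing to $z$ is the local degree of $\tilde f$ at $z$. Since $\deg\tilde f=d^n-1$, at least one preimage of $y$ reduces to $o$. If $\bar y\in S_j$ with $j<J$, then by (M2) the other $d^n-1$ preimages reduce to $S_{j+1}$. So for $t\leq J$, the event $x_t\in S$ has probability at least
$$\sum_{j=1}^Jd^{-n}(1-d^{-n})^{j-1}=1-(1-d^{-n})^J.$$
Thus $x_0,\dots,x_J$ all lie in $S$ with probability at least $1-(J+1)(1-d^{-n})^J$. To pass to the weak limit, it suffices to show that such points $x$ lie in a compact subset of $\Omega$ independent of $s$.

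Lift $o$ to an $O$-point $\tilde o$, and use affine coordinates $\zeta$ centered at $\tilde o$. Then
$$F(\tilde o+\zeta)=F(\tilde o)+dF_{\tilde o}(\zeta)+O(|\zeta|^2),$$
with $|F(\tilde o)|\leq|\varpi|$ and $|dF_{\tilde o}(\zeta)|=|\zeta|$. So $f(\tilde o+\zeta)$ reduces to a point of $H_o$ when $|\varpi|<|\zeta|<1$.

Now let $x_0=z\in S_j$ and $x_j\in S$. By (M2), the point $f^{j-1}(x)$ lies in the closed ball $|\zeta|\leq|\varpi|$. Also by (M2), $f^{j-1}$ maps the residue disc of $z$ isomorphically onto that of $o$. The preimages of the ball in these finitely many discs form the required compact set.
\end{proof}

\subsection{The entropy estimate}

\begin{pro}\label{proentropy}
If $0<\dim V<n$, then
$$\liminf_{T\to\infty}\frac1T\sum_{t<T}f^t_*\mu_V(\P^{n,\an}\setminus\Omega)\geq\frac{\eta}{16\,C_0J^2}.$$
\end{pro}

\begin{proof}[Proof of Proposition \ref{proentropy}]
A \emph{word} of length $|w|=m\geq1$ is a sequence $w=(u_0,\dots,u_{m-1})$ satisfying \eqref{eqrule} and ending with $u_{m-1}=o$. Its entries are necessarily $k$-points. For $z\in S$, let $wz$ be the word obtained by appending $z,\bar f(z),\dots,\bar f^{j(z)-1}(z)=o$. We call this appended block an \emph{excursion}.

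Let $Z_w$ be the part of $\Gamma_m$ supported in $\{w\}\times\P^n$, viewed as an effective $q$-cycle on $\P^n_k$. Put
$$p^\circ(w):=\frac{\deg Z_w}{d^{qm}\deg V}.$$
For $s\geq m$, let $p(w)$ be the probability that the itinerary of $x\in X_s$ begins with $w$. Let $p^*(w)$ be the probability that it begins with $w$ and that $x_m\notin S$. We use two lemmas.

\begin{lem}\label{lemwords}
For every word $w$ with $|w|\leq s$:
\begin{enumerate}
\item if $p(w)>0$, then $Z_w\neq0$;
\item $p(w)-p^*(w)\leq p^\circ(w)\leq p(w)$;
\item $\deg Z_{wz}=\mult_zZ_w$ for all $z\in S$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lemvertex}
Let $Z$ be a nonzero effective $q$-cycle on $\P^n$, with $q<n$. The points $z$ with $\mult_zZ>\frac{q+1}{q+2}\deg Z$ lie in a $q$-plane.
\end{lem}

Fix $s\geq T>2J$. Let $W$ be the longest word of length at most $T$ with which the itinerary of $x\in X_s$ begins. We let $W$ be empty if there is none. Let $B$ be the expected number of $t\in[0,T]$ with $x_t\notin S$.

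By Lemma \ref{lemwords} (i) and (ii), at most $d^{qm}\deg V$ words of length $m$ have positive probability. Hence
\begin{equation}\label{equpper}
\Ent(W)\leq qT\log d+\log(3\deg V).
\end{equation}

For a lower bound, we reveal $W$ one visit to $o$ at a time. Below, $\sum_w$ runs over the words with $|w|\leq T-J$ and $p(w)>0$. For such a word and $z\in S$, put $p_z:=p(wz)/p(w)$. Apply the chain rule for entropy, and keep only the terms corresponding to excursions. This gives
\begin{equation}\label{eqchain}
\Ent(W)\geq\sum_wp(w)\sum_{z\in S}(-p_z\log p_z).
\end{equation}

Fix $w$ and put
$$\theta_z:=\frac{\mult_zZ_w}{\deg Z_w}\in[0,1],\qquad a_z:=\frac{p^\circ(wz)}{p(w)},\qquad b_z:=p_z-a_z.$$
By Lemma \ref{lemwords},
$$a_z\leq\theta_zd^{-qj(z)}\qquad\text{and}\qquad 0\leq b_z\leq p^*(wz)/p(w).$$
The derivative of $-y\log y$ is at least $-1$ on $(0,1]$. Therefore
$$-p_z\log p_z\geq-a_z\log a_z-b_z\geq a_z\big(qj(z)\log d-\log\theta_z\big)-b_z,$$
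where the product is read as $0$ if $a_z=0$.

By Lemma \ref{lemvertex} and (M3), the points with $\theta_z>\frac{q+1}{q+2}$ contribute at most $3/4$ to $\sum a_z$. At the other points, $-\log\theta_z\geq\frac1{q+2}\geq\eta$. Substituting $a_z=p_z-b_z$, we obtain
\begin{equation}\label{eqstep}
\sum_{z}(-p_z\log p_z)\geq q\log d\sum_zj(z)p_z+\eta\Big(\sum_zp_z-\frac34\Big)-C_0J\sum_zb_z.
\end{equation}

We now sum over $w$. Put $A:=\sum_w\sum_zj(z)p(wz)$. This is the expected total length of the excursions which start at a time at most $T-J$. We have
$$\sum_wp(w)\geq\frac AJ,\qquad\sum_wp^*(w)\leq B,\qquad\sum_w\sum_zp^*(wz)\leq B.$$
Moreover $p(w)\sum_zp_z=p(w)-p^*(w)$. So \eqref{eqchain} and \eqref{eqstep} give
\begin{equation}\label{eqlower}
\Ent(W)\geq\Big(q\log d+\frac\eta{4J}\Big)A-(\eta+C_0J)B.
\end{equation}

Let $J\leq t\leq T-J$, and suppose that $x_{t-J},\dots,x_t$ all lie in $S$. Then one of $x_{t-J},\dots,x_{t-1}$ equals $o$. The time $t$ belongs to the excursion following the last such visit. Each time spent outside $S$ excludes at most $J+1$ values of $t$, so
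$$A\geq T-2J-(J+1)B.$$
Insert this in \eqref{eqlower} and compare with \eqref{equpper}. Since $q\log d+\eta/(4J)\leq C_0$, we get
$$4C_0J\,B\geq\frac{\eta T}{4J}-2C_0J-\log(3\deg V).$$

The right side does not depend on $s$. By Section \ref{subsecitin}, $B$ is the sum of the $\mu_{V,s}$-masses of the closed sets $f^{-t}(\P^{n,\an}\setminus\Omega)$, for $0\leq t\leq T$. So the inequality persists for the weak limit $\mu_V$. Dividing by $T$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemwords}]
Let $m=|w|$.

(i). If $p(w)>0$, then $w$ is a point of $\sV_{m-1}$. The morphism $\sV_m\to\sV_{m-1}$ is the blowup of the ideal generated by the $F_i$ on the last factor. The zero set of this ideal is finite and contains $w$. So the fiber over $w$ supports a nonempty Cartier divisor of $\sV_m$, and has dimension $q$.

(ii). Since $\Gamma_m\geq\{w\}\times Z_w$, formula \eqref{eqconserv} shows that for $y\in\P^n(k')$,
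\begin{equation}\label{eqlocal}
\#\{x\in X_s\mid(x_0,\dots,x_m)=(w,y)\}\geq i(y;\bar G_1\cdots\bar G_q\cdot Z_w).
\end{equation}

We claim that equality holds if $y\notin H_o$. Let $C$ be a component of $\Gamma_m$ through $(w,y)$. If $u_{m-1}$ is not identically $o$ on $C$, then $(u_{m-1},u_m)$ maps $C$ into the closure of the graph of $\bar f$. This forces $y\in H_o$. So $u_{m-1}\equiv o$ on $C$, and then $C\subseteq\{w\}\times\P^n$ by \eqref{eqrule}. This proves the claim.

By B\'ezout's theorem, the right sides of \eqref{eqlocal} add up to $d^{q(s-m)}\deg Z_w$. Summing over all $y$ gives $p(w)\geq p^\circ(w)$. Summing over $y\in S$, where equality holds by (M2), gives $p(w)-p^*(w)\leq p^\circ(w)$.

(iii). This assertion does not involve $s$, so we may take $s=m+j$, where $j=j(z)$. The common zeros of the $\bar\ell_a$ on $\Gamma_s$ lie over generic points of components. Such a zero lies over the $k$-point $wz$ only if its whole component does. So by \eqref{eqconserv}, exactly $\deg Z_{wz}$ elements of $X_s$ have an itinerary beginning with $wz$.

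By \eqref{eqrule}, these are the elements whose itinerary begins with $(w,z)$. By the equality case of \eqref{eqlocal}, their number is $i(z;\bar G_1\cdots\bar G_q\cdot Z_w)$. Here the $\bar G_a$ are generic linear combinations of the entries of $\bar F^{(j)}$. These entries generate the maximal ideal at $z$, because $\bar f^{j-1}$ is \'etale at $z$ and (M1) holds. So the intersection multiplicity is $\mult_zZ_w$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemvertex}]
Suppose that there are $q+2$ linearly independent such points. A general linear projection to $\P^{q+1}$ keeps them independent, so we may take their images to be the coordinate points. It sends $Z$ to a divisor of degree $e=\deg Z$, and does not decrease multiplicities. Every monomial in the equation of this divisor then has degree less than $e/(q+2)$ in each of the $q+2$ variables. This is absurd.
\end{proof}

\section{Periodic subvarieties}\label{secperiodic}
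In this section we prove Proposition \ref{properiodic}. Let $\bk$ be an algebraic closure of the function field of $\End_{\Q}$, and let $f\in\End(\bk)$ be the generic endomorphism. Let $R$ be its ramification divisor, which has degree $(n+1)(d-1)\geq3$. Put $B:=f(R)$.

Fix $0<q<n$. Let $\pi:G\to\P^n$ be the Grassmann bundle of $q$-dimensional subspaces of the tangent bundle. The differential of $f$ induces a rational self-map $\Phi$ of $G$. It is regular at $(x,P)$ whenever $P\cap\ker df_x=0$.

\subsection{The generic endomorphism}

\begin{thm}[{\cite[Theorem 1.2 and Corollary 3.5]{Fak}}]\label{thmfak}
Every irreducible periodic subvariety of $f$ is a point or $\P^n$. No periodic point of $f$ lies on $R$.
\end{thm}

\begin{lem}\label{lemfold}
The divisor $R$ is reduced and irreducible. There is a closed set $Z_0\subseteq B$ of dimension at most $n-2$ such that each point of $B\setminus Z_0$ has exactly one preimage on $R$. At this preimage, $f$ has the form $(z_1,\dots,z_{n-1},z_n^2)$ in suitable formal coordinates.
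\end{lem}

\begin{proof}[Proof of Lemma \ref{lemfold}]
Let $e_0,\dots,e_n$ be the coordinate points. Among the maps sending $e_0$ to $e_0$, those ramified at $e_0$ are defined by an $n\times n$ determinant. Its entries are the coefficients of $X_0^{d-1}X_l$ in $F_i$, for $i,l\geq1$, and these are independent variables. This hypersurface is normal. By homogeneity under changes of coordinates in the source and the target, the universal ramification divisor is normal. So $R$ is a normal hypersurface in $\P^n$, hence reduced and irreducible. The ramification index along $R$ is therefore $2$, which gives the normal form at a general point of $R$.

The conditions that $e_0$ and $e_1$ both map to $e_0$ are $2n$ independent linear conditions. Ramification at $e_0$ and at $e_1$ is then given by two irreducible determinants in the remaining variables. They are distinct, since only the first involves the coefficients of $X_0^{d-1}X_n$. So the pairs $x\neq x'$ in $R$ with $f(x)=f(x')$ form a set of dimension at most $3n-(2n+2)=n-2$.
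\end{proof}

\begin{lem}\label{lemhorizontal}
No proper irreducible subvariety of $G$ dominating $\P^n$ is periodic under $\Phi$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemhorizontal}]
Take complex polynomials $P_0,\dots,P_n$ of degree $d$ in $z_1,\dots,z_n$, with coefficients algebraically independent over $\Q$. The map with affine coordinates
$$f_i(z)=\frac{z_i^d+t(z_1+\dots+z_n)+t^2P_i}{1+t^2P_0}$$
is generic, so we may identify it with $f$. Suppose that there is a periodic cycle of proper subvarieties dominating $\P^n$. It is defined over some field $\kappa=\C((t^{1/e}))$.

Give $\kappa(z)$ the Gauss norm. Composition with $f$ is an isometry, and induces $z\mapsto z^d$ on the residue field $\C(z)$. In the frame $z_i\partial/\partial z_i$, the differential of $f$ is
$$A(z)=d\cdot I+t\sum_{i,j=1}^nz^{m_{ij}}N_{ij}+O(t^2).$$
Here $m_{ij}=\varepsilon_j-d\varepsilon_i$ and $N_{ij}=\varepsilon_i\,m_{ij}^{\mathsf T}$, where $\varepsilon_1,\dots,\varepsilon_n$ is the standard basis of $\Z^n$. The vectors $m_{ij}$ are distinct and do not lie in $d\Z^n$. The matrices $N_{ij}$ span $\mathfrak{gl}_n$.

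For every $r\geq1$, the space $E=H^0(\Gr(q,\C^n),\sO(r))$ is an irreducible representation $\rho$ of $\GL_n$. Let $\sI\subseteq E\otimes\kappa(z)$ consist of the forms vanishing on the generic fiber of our cycle. For $r$ large, $\sI$ is a nonzero proper subspace. Invariance gives $f^*\sI=\rho(A)\sI$.

The reduction of $\sI$ is invariant under $z\mapsto z^d$. A rational function with this invariance is constant. So the reduction is $E_1\otimes\C(z)$ for a nonzero proper subspace $E_1\subseteq E$. Choose a complement $E_2$. Then $\sI$ is the graph of a matrix $\tau:E_1\to E_2$ over $\kappa(z)$ with $|\tau|<1$. The invariance becomes
$$\tau\circ f-\tau=t\sum_{i,j}z^{m_{ij}}\Psi_{ij}+(\text{terms of norm}<|t|),$$
where $\Psi_{ij}$ is the block $E_1\to E_2$ of the action of $d^{-1}N_{ij}\in\mathfrak{gl}_n$.

If $|\tau|>|t|$, the leading coefficient of $\tau$ is invariant under $z\mapsto z^d$, so it is constant. Subtracting a constant from $\tau$ does not change the left side. After finitely many subtractions, we obtain a matrix $\tau_1$ over $\C(z)$ with
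$$\tau_1(z^d)-\tau_1(z)=\sum_{i,j}z^{m_{ij}}\Psi_{ij}.$$

Fix $m=m_{ij}$, and choose a total group ordering of $\Z^n$ with $m<0$. Expand $\tau_1$ as a generalized Laurent series with well-ordered support. Comparing coefficients shows that the coefficient of $z^{d^lm}$ is $-\Psi_{ij}$ for all $l\geq0$. These exponents form a decreasing sequence, so $\Psi_{ij}=0$. Hence $E_1$ is stable under $\mathfrak{gl}_n$, contradicting irreducibility.
\end{proof}

\subsection{Limits of periodic cycles}
Assume that Proposition \ref{properiodic} is false. Then for some $q$ there is a generic sequence $f_i\in\End(\Qb)$ such that each $f_i$ has a periodic cycle of irreducible subvarieties of dimension $q$. We will take limits of intersection numbers on these cycles. This is in the spirit of globally valued fields \cite{BDHS}, and the bound \eqref{eqtaut} below is a form of the tautological inequality of \cite{McQ}.

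Fix a nonprincipal ultrafilter on the indices $i$. The words ``limit'' and ``almost all'' refer to it. Embed $\bk$ in the ultrapower of $\Qb$ so that $f$ is the class of $(f_i)$. Any finite collection of subschemes, sections and inclusions of ideals over $\bk$ then specializes to $\Qb$ for almost all $i$. We drop the index $i$ from the notation.

Write the cycle as $(Y_a)_{a\in\Z/r}$, with $f(Y_a)=Y_{a+1}$. Let $\tilde Y_a$ be the normalization of $Y_a$, and let $\gamma_a:\tilde Y_a\dashrightarrow G$ be the map $x\mapsto(x,T_xY_a)$. Let $H$ be the hyperplane class. For a real Weil divisor $D$ on $\tilde Y_a$, put
$$\deg_aD:=(D\cdot H^{q-1})/\deg Y_a.$$
Let $e_a$ be the degree of $f:Y_a\to Y_{a+1}$. The projection formula gives
\begin{equation}\label{eqproj}
e_a\deg Y_{a+1}=d^q\deg Y_a,\qquad\deg_a(f^*D)=d\deg_{a+1}D.
\end{equation}

The ramification formula for the finite self-map $f^r$ of $\tilde Y_a$ gives $(1-d^r)\deg_aK_{\tilde Y_a}\geq0$. So $\deg_aK_{\tilde Y_a}\leq0$. Let $\mathcal S$ be the tautological subbundle on $G$. In codimension one there is a generic isomorphism $T_{\tilde Y_a}\to\gamma_a^*\mathcal S$. Hence $\deg_a\gamma_a^*\det\mathcal S^\vee\leq0$.

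Identify $G$ with the variety of pairs consisting of a point and a $q$-plane through it. The Pl\"ucker bundle is $\det\mathcal S^\vee\otimes\pi^*\sO(q+1)$. So $M:=\det\mathcal S^\vee\otimes\pi^*\sO(q+2)$ is very ample, and
\begin{equation}\label{eqtaut}
\deg_a\gamma_a^*M\leq q+2.
\end{equation}

\begin{lem}\label{lemgeneric}
For every closed set $\Sigma\subsetneq G_{\bk}$, the proportion of indices $a$ with $\gamma_a(\tilde Y_a)\subseteq\Sigma$ has limit $0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemgeneric}]
For $C$ constructible, let $m(C)$ be the limit of the proportion of $a$ such that $\gamma_a$ sends the generic point into $C$. The measure $\pi_*m$ is $f$-invariant and gives no mass to points. By Lemma \ref{lemrec} and Theorem \ref{thmfak}, it gives no mass to any proper closed set. So $m$ is invariant under the restriction of $\Phi$ to $\pi^{-1}(\P^n\setminus R)$, and its atoms dominate $\P^n$. By Lemmas \ref{lemrec} and \ref{lemhorizontal}, the only atom is $G$.
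\end{proof}

Let $\Sigma\subsetneq G_{\bk}$ be a closed subscheme. Let $\la_\Sigma$ be the family of effective divisors on the $\tilde Y_a$ obtained by taking the codimension one part of $\gamma_a^{-1}(\Sigma)$. Let $\la^{(j)}_\Sigma$ be the family whose member on $\tilde Y_a$ is the pullback under $f^j$ of the member of $\la_\Sigma$ on $\tilde Y_{a+j}$. We use the same notation for ideal sheaves. For $Z\subsetneq\P^n$, we write $\la_Z$ for $\la_{\pi^{-1}(Z)}$.

Let $\phi$ be obtained from finitely many such families by nonnegative linear combinations and coefficientwise minima and maxima. Define
$$\Theta(\phi):=\lim\frac1r\sum_a\deg_a\phi,$$
omitting the indices $a$ for which $\phi$ is not defined. If the ideal of $\Sigma$ is generated by sections of $M^c$, then $\deg_a\la_\Sigma\leq c(q+2)$ by \eqref{eqtaut}. So the terms of the sum are bounded independently of $a$ and $i$. By Lemma \ref{lemgeneric}, we may ignore all $a$ for which $\gamma_a(\tilde Y_a)$ lies in a given proper closed set. Thus $\Theta$ is additive and monotone. By \eqref{eqproj},
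\begin{equation}\label{eqinv}
\Theta(\la^{(j)}_\Sigma)=d^j\,\Theta(\la_\Sigma).
\end{equation}

\begin{pro}\label{procodim}
Let $\Sigma\subseteq G_{\bk}$ be a closed subscheme of codimension at least $2$. Suppose that $\pi(\Sigma)$ contains none of the divisors $f^t(R)$, $t\geq1$. Then $\Theta(\la_\Sigma)=0$.
\end{pro}

\begin{proof}[Proof of Proposition \ref{procodim}]
The proof rests on a dimension count.

\begin{lem}\label{lemcount}
Let $c\geq1$ be an integer. For $j\geq1$, let $\fa_j$ be an ideal sheaf on $G_{\bk}$ whose zero set has codimension at least $2$, such that $\fa_j\otimes M^{cd^j}$ is globally generated. Let $\Sigma'\subsetneq G_{\bk}$ be a closed subscheme with
$$\la^{(j)}_{\Sigma'}\leq\la_{\fa_j}\quad\text{and}\quad\Theta\big(\min(\la_{\Sigma'}^{(j)},\la_{\Sigma'}^{(j')})\big)=0\quad\text{for all } j\neq j'.$$
Then $\Theta(\la_{\Sigma'})=0$.
\end{lem}

Note that $\la_\Sigma$ is bounded by a multiple of the sum of the $\la_{\Sigma'}$, over the reduced irreducible components $\Sigma'$ of $\Sigma$. So we only need to consider integral subschemes.

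We first show that $\Theta(\la_Z)=0$ for all $Z\subseteq\P^n$ of codimension at least $2$. If not, take an integral counterexample $Z$ of minimal dimension. We may assume that $Z$ is not periodic. Indeed, if it is periodic, then by Theorem \ref{thmfak} it is a point, and $f$ is \'etale along its cycle $Z'$. So $f^{-1}(Z')=Z'\sqcup Z''$ as schemes, where $Z''$ contains no periodic point. By \eqref{eqinv}, $\Theta(\la_{Z''})=(d-1)\Theta(\la_{Z'})>0$, and we replace $Z$ by a suitable point of $Z''$.

For $j\neq j'$, the scheme $f^{-j}(Z)\cap f^{-j'}(Z)$ now has smaller dimension than $Z$. So $\Theta(\min(\la_Z^{(j)},\la_Z^{(j')}))=0$. Apply Lemma \ref{lemcount}, with $\fa_j$ the ideal of $\pi^{-1}f^{-j}(Z)$. It gives $\Theta(\la_Z)=0$, a contradiction.

It remains to treat an integral $\Sigma$ such that $D:=\pi(\Sigma)$ is a prime divisor. Choose generators of the ideal of $\Sigma$ which are bihomogeneous in the coordinates of the point and the Pl\"ucker coordinates. Include an equation of $D$ among them. The map $\Phi^j$ is given by $F^{(j)}$ on the point and by $\bigwedge^{q+1}dF^{(j)}$ on the Pl\"ucker coordinates. Substitute these formulas into the generators. We obtain generators of degree $O(d^j)$ of an ideal $\fa_j$, and $\la_\Sigma^{(j)}\leq\la_{\fa_j}$.

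The zero set of $\fa_j$ lies over $f^{-j}(D)$. Over the \'etale locus of $f^j$, it equals $\Phi^{-j}(\Sigma)$. By hypothesis, no component of $f^{-j}(D)$ lies in the ramification locus of $f^j$. So the zero set has codimension at least $2$.

By Theorem \ref{thmfak}, $D$ is not periodic. So for $j\neq j'$, the scheme $Z=f^{-j}(D)\cap f^{-j'}(D)$ has codimension $2$. We have $\min(\la_\Sigma^{(j)},\la_\Sigma^{(j')})\leq\la_Z$, and $\Theta(\la_Z)=0$ by the first part. Lemma \ref{lemcount} applies again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemcount}]
Let $g=\dim G$ and $\sR=\bigoplus_\nu H^0(G,M^\nu)$. Choose sections $A_j,B_j$ of $\fa_j\otimes M^{cd^j}$ whose divisors have no common component. Fix $l\geq1$, and let $\nu$ be large in terms of $l$. The constants $C_1,C_2$ below depend only on $G$, $M$ and $c$.

The scheme $A_j=B_j=0$ has dimension $g-2$ and degree $c^2d^{2j}(M^g)$. So the graded pieces of $\sR/(A_j,B_j)$ of degree at most $\nu$ have dimension at most $C_1d^{2j}\nu^{g-2}$. Filter $\sR$ by the powers of $(A_j,B_j)$. We see that $(A_j,B_j)^b$ has codimension at most $C_1b^2d^{2j}\nu^{g-2}$ in degree $\nu$.

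Put $b_j:=\lceil\nu/(C_2\sqrt l\,d^j)\rceil$. For $C_2$ large, the sum of these codimensions over $j\leq l$, with $b=b_j$, is less than $\dim\sR_\nu$. So there is a nonzero $\sigma\in\sR_\nu$ lying in $(A_j,B_j)^{b_j}$ for all $j\leq l$.

Put $\phi_j:=d^{-j}\la^{(j)}_{\Sigma'}$. Then
$$\la_{{\rm div}(\sigma)}\geq\frac{\nu}{C_2\sqrt l}\max_{j\leq l}\phi_j.$$
By \eqref{eqtaut}, $\Theta(\max_{j\leq l}\phi_j)\leq(q+2)C_2\sqrt l$. On the other hand,
$$\max_{j\leq l}\phi_j\geq\sum_{j\leq l}\phi_j-\sum_{j<j'\leq l}\min(\phi_j,\phi_{j'}).$$
By \eqref{eqinv} and the hypothesis, we get $l\,\Theta(\la_{\Sigma'})\leq(q+2)C_2\sqrt l$. Let $l\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{properiodic}}
\begin{proof}
We keep the assumption and the notation of the previous subsection. Let $\Sigma\subseteq G_{\bk}$ be the closure of the set of $(x,P)$ satisfying one of the following:
\begin{itemize}
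\item $f(x)\in Z_0$;
\item $f(x)\in B\setminus Z_0$, $x\in R$ and $\ker df_x\subseteq P$;
\item $f(x)\in B\setminus Z_0$, $x\notin R$ and $df_x(P)\subseteq T_{f(x)}B$.
\end{itemize}
Since $0<q<n$, it has codimension at least $2$. It lies over $f^{-1}(B)$. If $f^t(R)\subseteq f^{-1}(B)$ with $t\geq1$, then $f^t(B)=B$, contradicting Theorem \ref{thmfak}. So Proposition \ref{procodim} gives $\Theta(\la_\Sigma)=0$.

Let $W\subseteq G\times G$ be the closure of the set of pairs $(x_1,P_1),(x_2,P_2)$ such that $x_1\neq x_2$, both points lie off $R$, and $\Phi(x_1,P_1)=\Phi(x_2,P_2)$. Consider a point of $W$ with $x_1\in R$ and with neither entry in $\Sigma$.

We claim that $x_2=x_1$. Otherwise $x_2\notin R$ by Lemma \ref{lemfold}, and $\Phi$ is regular at both entries. Then $df(P_2)=df(P_1)\subseteq TB$, so $(x_2,P_2)\in\Sigma$. This proves the claim. Near our point of $W$, the point $x_2$ is obtained from $x_1$ by changing the sign of the coordinate $z_n$ of Lemma \ref{lemfold}. So there the ideal of the diagonal $\Delta=\{x_1=x_2\}$ equals the ideal of $\{x_1\in R\}$.

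Let ${\rm pr}_1,{\rm pr}_2:W\to G$ be the projections. We have shown that $I_\Delta\subseteq{\rm pr}_1^*\pi^*I_R$ away from ${\rm pr}_1^{-1}(\Sigma)\cup{\rm pr}_2^{-1}(\Sigma)$. Hence there is an integer $C\geq1$ such that, on $W$,
\begin{equation}\label{eqideal}
I_\Delta\cdot({\rm pr}_1^*I_\Sigma\cdot{\rm pr}_2^*I_\Sigma)^C\subseteq{\rm pr}_1^*\pi^*I_R.
\end{equation}

Now take an index $a$ with $e_a\geq2$ and $Y_a\not\subseteq f^{-1}(B)$. A Galois closure of $\tilde Y_a\to\tilde Y_{a+1}$ provides a normal variety $Y'$ and two distinct finite maps $h_1,h_2:Y'\to\tilde Y_a$ of the same degree, with $f\circ h_1=f\circ h_2$. In particular, $h_1^*H$ and $h_2^*H$ are numerically equivalent. We measure divisors on $Y'$ against this class, normalized so that it has degree $1$.

The map $(\gamma_ah_1,\gamma_ah_2)$ takes values in $W$, and its image does not lie in $\Delta$. The diagonal is cut out by forms of bidegree $(1,1)$, so its pullback to $Y'$ has degree at most $2$. Taking degrees in \eqref{eqideal} gives
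$$3\leq(n+1)(d-1)\leq2+2C\deg_a\la_\Sigma.$$

By \eqref{eqproj}, $\prod_ae_a=d^{qr}$. Also $e_a\leq d^n$ for all $a$. So $e_a\geq2$ for a proportion at least $q/n$ of the indices. Therefore $\Theta(\la_\Sigma)\geq q/(2Cn)>0$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{secproof}

\begin{proof}[Proof of Theorem \ref{thmlocal}]
A small point is preperiodic, so let $0<\dim V<n$. Choose a number field over which $f$ and $V$ are defined, and a place of it above the mild place. Suppose that $V$ lies in no proper irreducible preperiodic subvariety. The complement of $\Omega$ is closed. So Propositions \ref{proaverage}, \ref{promuf} and \ref{proentropy} give
$$\frac\eta{16\,C_0J^2}\leq\mu_f(\P^{n,\an}\setminus\Omega)\leq(J+1)(1-d^{-n})^J.$$
This contradicts \eqref{eqJ}.
\end{proof}

\begin{cor}\label{corcriterion}
Every $f\in U(\Qb)$ with a mild place has the finiteness property.
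\end{cor}

\begin{proof}[Proof of Corollary \ref{corcriterion}]
Let $V\subsetneq\P^n$ be closed. The Zariski closures of the sets $\{x\in V(\Qb)\mid\hh(x)<\epsilon\}$ decrease with $\epsilon$, so they stabilize. Every irreducible component of the stable closure is small. By Theorem \ref{thmlocal}, it lies in a proper irreducible preperiodic subvariety. Since $f$ is finite, Proposition \ref{properiodic} shows that this subvariety is a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmadelic}]
By Proposition \ref{promild}, there is a prime $p$ with $\sD^\circ(\overline{\F}_p)\neq\emptyset$. The points of $\P^N(\C_p)$ reducing to $\sD^\circ$ form a nonempty open set. Its intersection $W$ with $U(\C_p)$ is still open and nonempty. If some embedding $\Qb\hookrightarrow\C_p$ sends $f$ into $W$, then $f\in U(\Qb)$ and $f$ has a mild place. So Corollary \ref{corcriterion} applies on a nonempty adelic open set.
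\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdensity}]
For a finite place $v$ of $K$, let $k_v$ be the residue field and put $c_v:=|\sD^\circ(k_v)|/|\P^N(k_v)|$. The generic fiber of $\sD^\circ$ is geometrically irreducible of dimension $N-1$. By the Lang--Weil estimate,
$$c_v=|k_v|^{-1}+O(|k_v|^{-3/2}).$$
Hence $\sum_vc_v=\infty$.

Order $\P^N(K)$ by height. For any finite set $\mathcal M$ of finite places, its points are equidistributed in $\prod_{v\in\mathcal M}\P^N(k_v)$, and proper closed subsets have density zero; see \cite{Pey}. By Corollary \ref{corcriterion}, the maps without the finiteness property have upper density at most $\prod_{v\in\mathcal M}(1-c_v)$. This product tends to $0$ as $\mathcal M$ grows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corcons}]
If $f$ has the finiteness property, every sequence of distinct points with $\hh(x_i)\to0$ is generic in $\P^n$. This gives (i), and (ii) follows from Theorem \ref{thmyuan}. For (iii), note that $f^{-t}(x)$ is a finite set of points of canonical height $d^{-t}\hh(x)$.
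\end{proof}

\end{document}
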